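# Universality of the scaling limit of loop-erased random walk in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a sequence of Markov chains whose paths converge to Brownian motion in a bounded open subset of $\mathbb R^2$ or $\mathbb R^3$. Suppose that two independent walks started close together have a definite chance of meeting. We prove that the loop-erased paths then converge to a simple curve whose law does not depend on the chains. In a simply connected planar domain this curve is SLE$_2$, and in dimension 3 it is Kozma's limit. No planarity, reversibility or rate of convergence is assumed. For the convergence of finitely many branches of the associated spanning tree, the meeting condition is both necessary and sufficient. The results apply to all lattice walks attracted to the Gaussian law, and to the walk on the supercritical percolation cluster in $\mathbb Z^3$, as conjectured by Kozma.

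## 1. Introduction

**General remarks about universality.**
Loop-erasure depends on exact coincidences of vertices, and these are lost in the scaling limit. It is therefore not clear why two walks with the same limit should have loop-erasures with the same limit. The purpose of this paper is to give a condition under which they do.

Schramm [Sch00] proved that subsequential limits of loop-erased random walk (LERW) on $\mathbb Z^2$ are simple paths. He also showed that if the limit exists and is conformally invariant, then it is the process now called SLE$_2$. Lawler, Schramm and Werner [LSW04] removed this assumption, and Zhan [Zha08] treated finitely connected domains. Yadin and Yehudayoff [YY11] extended the convergence to irreducible planar graphs on which the walk tends to Brownian motion. Planarity is essential to their argument.

In dimension 3, Kozma [Koz07] constructed the limit for $\mathbb Z^3$. He conjectured that his results extend to random graphs such as the supercritical percolation cluster. Sapozhnikov and Shiraishi [SS18] showed that the limit is simple. Recently Cai, Li and Shiraishi [CLS26], building on [Cai26], characterized it by means of the Brownian loop soup. They deduced convergence for simple random walk in Lipschitz domains, as well as invariance under inversion. They also announce work with Croydon on universality for the three-dimensional spanning tree. Our method is different, and uses none of these three-dimensional results.

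**The model, and its scaling limit.**
Let $d\in\{2,3\}$, and let $D\subset\mathbb R^d$ be bounded and open. A **chain** consists of a finite set $V$ of vertices, a position in $\mathbb R^d$ for each vertex, and a substochastic matrix $p$ on $V$ whose Markov chain a.s. dies. Distinct vertices may have the same position. Metric statements about vertices refer to their positions.

The **walk** $X=(X_0,\dots,X_T)$ is the sequence of vertices visited before death, and $\mathsf{LE}(X)$ is its chronological loop-erasure. We interpolate paths linearly and regard them as curves. The distance between two curves is the infimum of their uniform distance over increasing reparameterizations.

Two walks **meet in** a ball $B$ if there is a vertex which each of them visits before its first exit from $B$. Consider the following conditions on a sequence of chains $V_n$.

**(B)** Every point of $D$ is a limit of vertices $x_n\in V_n$. Whenever $x_n\to z\in D$, the walk from $x_n$ converges in law to Brownian motion from $z$ stopped on $\partial D$.

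**(I)** There is a $c_0>0$ with the following property. For every ball $B(z,r)$ with closure in $D$, and all $x_n,y_n\to z$, independent walks from $x_n$ and $y_n$ meet in $B(z,r)$ with probability at least $c_0-o(1)$.

**Theorem 1.1 (Universality).** *For every $o\in D$ there is a probability measure $\Lambda_{D,o}$ on curves such that the following holds. If a sequence of chains satisfies* (B) *and* (I)*, and $x_n\to o$, then the loop-erasure of the walk from $x_n$ converges in law to $\Lambda_{D,o}$.*

*The limit is a.s. a simple curve from $o$ to $\partial D$, which lies in $D$ apart from its last point. If $d=2$ and $D$ is simply connected, it is the time reversal of radial* SLE$_2$*, aimed at $o$ and started according to harmonic measure from $o$.*

Condition (B) alone is not enough. Take simple random walk on $\mathbb Z^2\times(\mathbb Z/n^{10}\mathbb Z)^3$, and let the position be the first two coordinates divided by $n$. Five-dimensional Brownian motion has no loops, so the loop-erasure tends to planar Brownian motion. For the same reason, when $d\ge4$ condition (B) by itself implies that the loop-erasure tends to Brownian motion.

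**The spanning tree, and the necessity of (I).**
Add a root to $V$, and regard death as a step to the root. Choose a spanning tree oriented towards the root, with probability proportional to the product of the transition probabilities of its edges. For simple random walk this is the wired uniform spanning tree. The **branch** of $x$ is the set of vertices of $V$ on the tree path from $x$ to the root.

Given distinct $o_1,\dots,o_m\in D$, set $D^1:=D$. Inductively, sample $\gamma^l$ from $\Lambda_{D^l,o_l}$ and set $D^{l+1}:=D^l\setminus\gamma^l$. We call $\bigcup_l\gamma^l$ the **continuum tree** spanned by these points.

**Theorem 1.2.** *Assume* (B)*. The following are equivalent.*

(i) *Condition* (I) *holds.*

(ii) *Whenever $x_n^l\to o_l\in D$, $l=1,\dots,m$, with the $o_l$ not necessarily distinct, the union of the branches of the $x_n^l$ converges in law, in the Hausdorff metric, to the continuum tree spanned by $\{o_1,\dots,o_m\}$.*

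**Conformal invariance.**
Moving the vertices of a chain does not affect loop-erasure, so universality implies conformal invariance. The next statement recovers the invariance results of [LSW04], [Zha08] and [CLS26] for bounded domains, with no assumption on the boundary.

**Corollary 1.3.** *If $d=2$ and $\phi:D\to D'$ is a conformal homeomorphism between bounded open sets, then $\phi_*\Lambda_{D,o}=\Lambda_{D',\phi(o)}$.*

*If $d=3$, let $\phi$ be a Möbius map with pole outside $\overline D$, and set $h:=|\phi'|^{1/2}$. Then $\Lambda_{\phi(D),\phi(o)}$ is the image under $\phi$ of $\Lambda_{D,o}$ weighted by $h(\text{last point})/h(o)$.*

**Some examples.**
Call $D$ **tame** if Brownian motion started at any point of $\partial D$ a.s. enters $\mathbb R^d\setminus\overline D$ immediately. Lipschitz domains are tame.

**Corollary 1.4.** *Let $D$ be tame. Scale either of the following walks by $\delta$, start it at a point tending to $o\in D$, and kill it when it leaves $D$. Then its loop-erasure tends in law to $\Lambda_{D,o}$ as $\delta\to0$, and Theorem 1.2*(ii) *holds.*

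(a) *A walk with i.i.d. steps $\xi_k$ whose support generates $\mathbb Z^d$, such that $(\xi_1+\dots+\xi_k)/\beta_k$ tends to the standard Gaussian law for some constants $\beta_k>0$.*

(b) *Simple random walk on the infinite cluster of supercritical bond percolation on $\mathbb Z^d$, for almost every configuration.*

After a linear change of positions, (a) covers all steps with mean zero and finite variance that generate $\mathbb Z^d$. We shall also see that (B) implies (I) for planar graphs.

**The idea of the proof.**
The law of LERW does not depend on the order in which the vertices are cleared of loops (Section 3). Given two chains, we cut space into thin slabs, and splice the chains so that one is used in the even slabs and the other in the odd slabs. If we first clear the even slabs, the path is already almost simple, and looks like the LERW of the first chain. If we first clear the odd slabs, it looks like the LERW of the second chain. Hence the two LERWs look alike (Section 6). Most of the work goes into justifying the words "almost simple" (Sections 4 and 5).

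The statement about the order is a variant of a theorem of Cao [Cao22], who used it to construct scaling limits on spaces where points are not polar. The idea of splicing two graphs is due to Kozma [Koz07], who replaces one cube at a time and needs quantitative estimates to do so.

## 2. Background and conventions

**Curves.**
Let $N_r(\alpha)$ be the largest number of non-overlapping subarcs of $\alpha$ with diameter at least $r$. A uniformly bounded family of curves is precompact iff each $N_r$ is bounded on it (see [AB99]). Deleting loops from a path does not increase $N_r$. Hence (B) implies that the loop-erasures are tight.

Deleting loops moves a path by at most the largest diameter of a loop in it. Consequently, *if paths $\alpha_n$ tend to a simple curve, then any paths obtained from them by deleting loops tend to the same curve.*

The **$r$-net** of a path $X$ is the sequence of times $t_0=0,t_1,\dots$, where $t_{m+1}$ is the first time after $t_m$ at which $X$ is outside $B(X_{t_m},r)$. It has at most $1+N_r(X)$ elements. Every subpath of diameter at least $2r$ contains one of them. For Brownian motion stopped on $\partial D$ we have $\mathbf E N_r=O(r^{-2})$.

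**The use of (B).**
Compact sets $K\subset D$ and radii are fixed before $n\to\infty$, unless we say otherwise. We usually suppress the index $n$. Terms $o(1)$ are uniform over starting vertices and centers in compact subsets of $D$.

The law of the stopped Brownian curve is continuous in its starting point, by reflection coupling. Thus (B) and compactness show that the Prohorov distance between the walk and Brownian motion from the same point is $o(1)$. In particular, probabilities of hitting given balls before leaving another ball are within $o(1)$ of their Brownian values.

A Brownian curve contains no line segment, and it ends on $\partial D$. So for each $\epsilon>0$, the walk has probability $o(1)$ of making a step longer than $\epsilon$, or of dying farther than $\epsilon$ from $\partial D$. We call these events **accidents**, with $\epsilon$ understood to be much smaller than the radii under discussion.

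A Brownian curve stays in $D$ until its last point. Therefore, given $x_n\to o\in D$ and $\eta>0$, there is a compact $K\subset D$ such that for large $n$

$$\mathbf P[\text{the part of }X\text{ after it first leaves }K\text{ has diameter}\ge\eta]<\eta. \tag{2.1}$$

**The erased loops.**
Write $p(\omega)$ for the product of the transition probabilities along a path $\omega$. Let $G_A(x,y)$ be the sum of $p(\omega)$ over paths from $x$ to $y$ in $A$.

Let $\gamma=\mathsf{LE}(X)$, and let $b_i$ be the last time at which $X$ visits $\gamma_i$. Set $a_0:=0$ and $a_i:=b_{i-1}+1$. The loop erased at $\gamma_i$ is $L_i:=X[a_i,b_i]$. From time $a_i$ on, the walk stays in $A_i:=V\setminus\gamma[0,i-1]$. Hence

$$\mathsf{LE}(X[0,\sigma])\text{ is }\gamma[0,i-1]\text{ followed by }\mathsf{LE}(X[a_i,\sigma]),\qquad \sigma\ge a_i. \tag{2.2}$$

The paths with a given loop-erasure $\gamma$ are obtained by inserting at each $\gamma_i$ an arbitrary loop in $A_i$ (see [LL10, Chapter 9]). Their total weight is therefore $p(\gamma)\prod_iG_{A_i}(\gamma_i,\gamma_i)$, and for a loop $\ell$ at $\gamma_i$ in $A_i$,

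$$\mathbf P[L_i=\ell\mid\gamma]=p(\ell)/G_{A_i}(\gamma_i,\gamma_i). \tag{2.3}$$

**Wilson's algorithm.**
The spanning tree may be generated by taking the vertices in any order. From each vertex one runs a walk until it hits the current tree or dies, and adds the loop-erasure of this walk [Wil96]. This does not require reversibility. In particular, each branch has the law of a loop-erased walk.

**Hitting a loop-erasure.**
We need the following result of Lyons, Peres and Schramm [LPS03, Lemma 4.1; see Remark 1.3 there for killed chains].

**Lemma 2.1.** *Let $X$ and $W$ be independent walks of the same chain, with arbitrary starting vertices. Let $X'$ be $X$ preceded by a fixed finite sequence of vertices. Then*
$$\mathbf P[W\cap\mathsf{LE}(X')\neq\emptyset]\ge2^{-8}\,\mathbf P[W\cap X\neq\emptyset].$$

## 3. Erasing loops in a different order

For a vertex $v$, let $E_v$ be the operation that deletes the part of a path between its first and last visits to $v$. For an ordered set $S=(v_1,\dots,v_k)$, put $E_S:=E_{v_k}\circ\dots\circ E_{v_1}$. These operations preserve the endpoints of a path.

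**Lemma 3.1.** *For every chain and every ordering of $V$, the path $E_VX$ has the same law as $\mathsf{LE}(X)$.*

This is essentially [Cao22, Lemma 2.9]. Here is a short proof.

*Proof.* Let $\Delta(A):=\det(I-p|_A)$ and $F_A(Q):=\Delta(A\setminus Q)/\Delta(A)$. By Cramer's rule, $F_A(\{v\})=G_A(v,v)$. Clearly
$$F_A(Q\cup Q')=F_A(Q)\,F_{A\setminus Q}(Q').$$

Call a path **$S$-simple** if it visits each vertex of $S$ at most once. Every image under $E_S$ is $S$-simple. We claim that for every $A\subset V$ and every $S$-simple path $\omega$ in $A$,

$$\sum_{\omega'\subset A:\ E_S\omega'=\omega}p(\omega')=p(\omega)\,F_A(S\cap\omega). \tag{3.1}$$

This is trivial for $S=\emptyset$. Assume it for $S$, and append a new vertex $v$. Let $\omega$ be $(S\cup\{v\})$-simple. If $v\notin\omega$, nothing changes. Otherwise, set $Q:=S\cap\omega$. The $S$-simple preimages of $\omega$ under $E_v$ are obtained by inserting at $v$ an $S$-simple loop $\ell$ in $A\setminus Q$. The new left side of (3.1) is therefore
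$$p(\omega)F_A(Q)\sum_\ell p(\ell)F_{A\setminus Q}(S\cap\ell).$$
By (3.1) for $S$ and $A\setminus Q$, the last sum is the total weight of all loops at $v$ in $A\setminus Q$. That weight is $F_{A\setminus Q}(\{v\})$, and the claim follows.

For $S=V$, the right side of (3.1) is the total weight of the paths with loop-erasure $\omega$. The probability of dying at the last vertex contributes the same factor to both laws. ∎

## 4. First consequences of the meeting condition

In this section and the next we assume (B) and (I). The **exit law** of a ball is the law of the first vertex visited outside it, with an extra value for earlier death.

**Lemma 4.1 (Coupling).** *If $\overline{B(z,r)}\subset D$ and $x_n,y_n\to z$, then the total variation distance between the exit laws of $B(z,r)$ from $x_n$ and from $y_n$ tends to $0$.*

*Proof.* Let $u_n(v)$ be the mass that the exit law from $v$ gives to some set $F_n$. Let $\psi(t)$ be the $\limsup$ in $n$ of the oscillation of $u_n$ on $B(z,t)$. We must show that $\psi(0+)=0$. Along a subsequence, choose $v_n,w_n\to z$ with $u_n(v_n)-u_n(w_n)\to\psi(0+)$.

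Let $t<r/2$, and kill the chain when it leaves $B(z,t)$. By (I), Lemma 2.1 and Wilson's algorithm, the branches of $v_n$ and $w_n$ merge with probability at least $2^{-9}c_0$ for large $n$. Branches that merge have the same last vertex. So the two exit laws of $B(z,t)$ can be coupled to agree with this probability. Barring accidents, the exit vertices lie in $B(z,2t)$. The Markov property gives
$$\psi(0+)\le(1-2^{-9}c_0)\,\psi(2t).$$
Now let $t\to0$. ∎

By compactness, the lemma has a uniform version. Given $K$, a small $r$ and $\eta>0$, there is an $\epsilon>0$ such that for large $n$, the exit laws of $B(x,r)$ from $x\in K$ and from any $y\in B(x,\epsilon)$ differ by less than $\eta$.

**Lemma 4.2 (Harnack inequality).** *There is a constant $C_1=C_1(d)$ with the following property. Let $\overline{B(w,4\rho)}\subset D$ and $f:V_n\to[0,1]$. Let $u(v)$ be the mean of $f$ under the exit law of $B(w,3\rho)$ from $v$, with death counted as $0$. Then, uniformly in $f$,*
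$$u(x)\le C_1u(y)+o(1),\qquad x,y\in B(w,5\rho/2).$$

*Proof.* Take any sequence of such functions $u_n$, with centers $w_n\to w$. By Lemma 4.1 they are asymptotically equicontinuous on compact subsets of $B(w,3\rho)$. So a subsequence converges locally uniformly to a continuous function. By (B), the limit has the mean value property. Apply the classical Harnack inequality to it. ∎

We next pass from (I) to an estimate at a fixed ratio of scales. Let $U_\delta$ be any translate of the union of slabs $\{z:\operatorname{dist}(z_1,\delta\mathbb Z)<\delta/8\}$.

**Lemma 4.3.** *There is a $c_1>0$, depending only on $c_0$ and $d$, with the following property. Let $\overline{B(z,r)}\subset D$ and $\delta\le r/100$. For large $n$, independent walks from any $x,y\in B(z,r/4)$ meet in $B(z,r)$, at a vertex of $U_\delta$, with probability at least $c_1$.*

*Proof.* Scale so that $r=1$. Let $Q$ be the set of $w\in\epsilon\mathbb Z^d$ such that $1/2\le|w-z|\le3/4$ and $B(w,\delta/16)\subset U_\delta$. For small $\epsilon$ we have $|Q|\asymp\epsilon^{-d}$, with absolute constants.

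By (I) and compactness, we may fix $\epsilon$ so small that the following holds for large $n$. For every $w\in Q$, walks from any two vertices of $B(w,\epsilon)$ meet in $B(w,\delta/16)$ with probability at least $c_0/2$.

Let $J$ count the $w\in Q$ such that both of our walks enter $B(w,\epsilon)$ before leaving $B(z,1)$. Let $J'\le J$ count those $w$ for which the continuations after these entrances meet in $B(w,\delta/16)$. The Markov property gives $\mathbf EJ'\ge(c_0/2)\mathbf EJ$, and so
$$\mathbf P[J'>0]\ge(c_0/2)^2(\mathbf EJ)^2/\mathbf E[J^2].$$

Up to $o(1)$, the moments of $J$ may be computed with Brownian motions. Let $g(t):=\log(4/t)$ if $d=2$, and $g(t):=1/t$ if $d=3$. Brownian motion hits $B(w,\epsilon)$ before leaving $B(z,1)$ with probability of order $1/g(\epsilon)$. It hits both $B(w,\epsilon)$ and $B(w',\epsilon)$ with probability at most $Cg(|w-w'|+\epsilon)/g(\epsilon)^2$. Since $g(|\cdot|)^2$ is locally integrable,
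$$\mathbf EJ\ge c\,\epsilon^{-d}g(\epsilon)^{-2},\qquad \mathbf E[J^2]\le C\epsilon^{-2d}g(\epsilon)^{-4}.$$
The lemma follows. ∎

## 5. The limits are simple

Let $X$ start at $x_n\to o\in D$, and let $\gamma=\mathsf{LE}(X)$. The main task is to show that a walk started near $\gamma$ is likely to hit it. For simple random walk on $\mathbb Z^3$ this is proved in [Koz07] and [SS18], by way of cut points, which are not available to us.

The plan is as follows. We first show that near every point of $\gamma$ the walk has erased a relatively large loop. We then show that, given $\gamma$, such a loop is unlikely to be attached at a place where $\gamma$ is hard to hit.

**Lemma 5.1.** *There are $\theta_0,c_2\in(0,1)$, depending only on $c_0$ and $d$, with the following property. Fix $K$ and a small $\rho>0$, and let $n$ be large. Condition on $X[0,t]$, where $t$ is a stopping time and $X_t=x\in K$. Let $\tau$ be the next exit time from $B(x,\rho)$.*

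*Then with probability at least $c_2$ there are $\sigma\in[t,\tau)$ and $v\in\mathsf{LE}(X[0,\sigma])$ such that $|v-X_\sigma|\ge\theta_0\rho$ and $X$ visits $v$ during $(\sigma,\tau)$.*

We call $X[t,\tau]$ an **attempt of radius $\rho$**, and we call the event in the lemma a **success**. Suppose that the attempt succeeds, and that $\sigma\in[a_i,b_i]$. Since $v$ is visited after $\sigma$, it is not on $\gamma[0,i-1]$. By (2.2), it is on $L_i$. Hence $\operatorname{diam}L_i\ge\theta_0\rho$.

*Proof.* Let $\sigma+1$ be the first exit time after $t$ from $B:=B(x,\rho/2)$. Set
$$A:=\mathsf{LE}(X[0,\sigma])\setminus B(X_\sigma,\theta_0\rho).$$
Let $\nu$ be the exit law of $B(x,3\rho/32)$ from $x$. Let $W$ be an independent walk with initial law $\nu$, killed on leaving $B$.

Barring accidents, $W$ starts in $B(x,\rho/8)$. By Lemmas 4.3 and 2.1, it hits $\mathsf{LE}(X[0,\sigma])$ with probability at least $2^{-8}c_1-o(1)$. Again barring accidents, $X_\sigma$ is at distance at least $\rho/4$ from $W_0$. Points are polar for Brownian motion, so we may fix $\theta_0$ such that $W$ hits $B(X_\sigma,\theta_0\rho)$ with probability less than $2^{-10}c_1$. Therefore $\mathbf P[W\text{ hits }A]\ge2^{-9}c_1$.

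Now condition on $X[0,\sigma+1]$. Barring accidents, $X_{\sigma+1}\in B(x,3\rho/4)$. Then $X$ returns to $B(x,\rho/32)$ before $\tau$ with probability at least an absolute constant. Apply Lemma 4.2 to $f(y):=\mathbf P_y[\text{hit }A\text{ before leaving }B]$. It shows that after this return, $X$ hits $A$ before leaving $B$ with probability at least $\nu(f)/C_1-o(1)$. Since $\mathbf E\,\nu(f)\ge2^{-9}c_1$, the lemma follows. ∎

Set $\rho_j:=2^{-j}$. Given $K$ and $\theta$, let $\mathcal A_k$ be the following event: for every $s$ with $\gamma_s\in K$, there are $j\in[k,2k]$ and $i\ge s$ such that
$$\gamma[s,i]\subset B(\gamma_s,\rho_j),\qquad\operatorname{diam}L_i\ge\theta\rho_j. \tag{5.1}$$

**Lemma 5.2.** *There is a $\theta\in(0,1)$, depending only on $c_0$ and $d$, such that for every $K$,*
$$\lim_{k\to\infty}\liminf_{n\to\infty}\mathbf P[\mathcal A_k]=1.$$

*Proof.* Choose $M$ with $(1-c_2)^M\le1/64$, and set $\theta:=\theta_0/(8M)$. Let $K'\subset D$ be a compact neighborhood of $K$, and let $k$ be large. Consider the $(\rho_{2k}/16)$-net of $X$. The corresponding Brownian count has mean $O(16^k)$. So the net has at most $32^k$ elements, with probability $1-O(2^{-k})-o(1)$.

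From each net time $t$ with $X_t\in K'$, make consecutive attempts. Begin with $M$ attempts of radius $\rho_{2k}/(8M)$, continue with $M$ attempts of radius $\rho_{2k-1}/(8M)$, and so on up to radius $\rho_k/(8M)$. Barring accidents, an attempt moves the walk by at most twice its radius. So the walk stays within $\rho_j/2$ of $X_t$ until the attempts with index $j$ are over.

The probability that all these attempts fail, with no accident, is at most $64^{-k}$. Hence, with probability $1-O(2^{-k})-o(1)$, there is a success for every such $t$.

Given $s$ with $\gamma_s\in K$, let $t$ be the first net time with $t\ge a_s$. Barring accidents, $t$ exists and $X[a_s,t]\subset B(\gamma_s,\rho_{2k}/4)$. A successful attempt with index $j$ gives a time $\sigma\ge a_s$ with $X[a_s,\sigma]\subset B(\gamma_s,\rho_j)$. The index $i$ for which $\sigma\in[a_i,b_i]$ satisfies (5.1). ∎

For the second half of the plan we re-root the erased loops, in the spirit of the loop measure [LW04]. Lemma 4.2 has an additive error, so we must first discard some exceptional loops.

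Fix $w$ and $\rho$ with $\overline{B(w,4\rho)}\subset D$, and write $B_m:=B(w,m\rho)$. Let $H(x,\cdot)$ be the exit law of $B_3$ from $x$. Set $\nu:=H(w_n,\cdot)$, where $w_n$ is a vertex closest to $w$.

A **crossing** is the first exit from $B_2$ after a visit to $B_1$. Let $x$ be the vertex at which it occurs, and let $y$ be the first vertex from then on that is outside $B_3$. The crossing is **regular** if $H(x,y)\le2C_1\nu(y)$.

For a set $O\supset B_4$, let $M_O$ be the largest expected number of crossings, over starting vertices in $B_1$, which follow a visit to $B_1$ made before leaving $O$. By (B), a walk from $B_1$ has probability bounded below of completing a crossing and then leaving $O$, or dying, before it returns to $B_1$. So $M_O$ is bounded for large $n$. When $O$ is a ball with closure in $D$, the bound depends only on the ratio of its radius to $\rho$.

**Lemma 5.3.** (i) *With probability $1-o(1)$, all crossings of $X$ are regular.*

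(ii) *Let $J$ be a set of indices, determined by $\gamma$, such that $\gamma_J:=\{\gamma_i:i\in J\}\subset B_1$. Consider the event that some $L_i$, $i\in J$, stays in $O$, leaves $B_3$, and has a regular first crossing. Given $\gamma$, its probability is at most*
$$2C_1M_O\,\mathbf P_\nu[\text{an independent walk hits }\gamma_J\text{ before leaving }O].$$

*Proof.* (i) For $x\in B(w,5\rho/2)$, set $F_x:=\{y:H(x,y)>2C_1\nu(y)\}$. By Lemma 4.2,
$$H(x,F_x)\le C_1\nu(F_x)+o(1)\le H(x,F_x)/2+o(1).$$
Thus $H(x,F_x)=o(1)$. Crossings occur at stopping times, their number is tight, and barring accidents they occur in $B(w,5\rho/2)$. This proves (i).

(ii) Let $e_i$ be the probability that a walk from $\gamma_i$ exits $B_2$ without hitting $\gamma[0,i-1]$. Let $q_i(y)$ be the probability that a walk from $y$ hits $\gamma_i$ before hitting $\gamma[0,i-1]$ or leaving $O$.

Cut $L_i$ at its first crossing, and again at the following exit vertex $y$ from $B_3$. The possible first pieces have total weight at most $e_i$. Given the first piece, regularity bounds the weight of the second pieces ending at $y$ by $2C_1\nu(y)$. The third pieces have weight at most $q_i(y)G_{A_i}(\gamma_i,\gamma_i)$. By (2.3), the probability in question is at most
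$$2C_1\sum_y\nu(y)\sum_{i\in J}q_i(y)e_i.$$

Now read the pieces in the other order. The product $q_i(y)e_i$ is the probability that a walk $W$ from $y$ reaches $\gamma_i$ within $O$, then exits $B_2$, and avoids $\gamma[0,i-1]$ throughout. On this event, $i$ is the least index of a vertex of $\gamma$ visited by $W$ up to that exit. Hence different indices $i$ correspond to different crossings of $W$. Apply the Markov property at the first visit to $\gamma_J$. It gives
$$\sum_{i\in J}q_i(y)e_i\le M_O\,\mathbf P_y[\text{hit }\gamma_J\text{ before leaving }O].\qquad∎$$

Let $\Gamma_s(r)$ be the set of $\gamma_i$, $i\ge s$, such that $\gamma[s,i]\subset B(\gamma_s,r)$.

**Proposition 5.4 (Hitting the LERW).** *Let $K\subset D$ be compact, $r<\operatorname{dist}(K,\partial D)/2$, and $\eta>0$. There is an $\epsilon>0$ such that for large $n$ the following holds with probability at least $1-\eta$. For every $s$ with $\gamma_s\in K$, and every $x\in B(\gamma_s,\epsilon)$,*
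$$\mathbf P_x[\text{an independent walk hits }\Gamma_s(r)\text{ before leaving }B(\gamma_s,r)]\ge1-\eta. \tag{5.2}$$

*Proof.* We first prove the statement with the right side of (5.2) replaced by a constant $\eta_0>0$ that depends only on $c_0$ and $d$.

Fix $j_0$ with $4\rho_{j_0}\le r$, and let $k>j_0$ be large. For $j\in[j_0,2k]$, put $\rho_j':=\theta\rho_j/8$. Consider the pairs $(w,\rho_j')$, where $w\in(\rho_j'/2)\mathbb Z^d$ is within $2\rho_j$ of $K$. Let $\mathcal R_k$ be the event that all crossings of $X$ are regular, for each of these finitely many pairs. Its probability is $1-o(1)$.

Condition on $\gamma$, and fix $s$ with $z:=\gamma_s\in K$. Set
$$h_j(s):=\min_{y\in B(z,\rho_j)}\mathbf P_y[\text{hit }\Gamma_s(r)\text{ before leaving }B(z,4\rho_j)].$$
For $i\ge s$, say that $L_i$ has **type $j$** if (5.1) holds and $L_i\subset B(z,4\rho_j)$. Say that $L_i$ is **large** if $\gamma_i\in B(z,\rho_k)$ and $L_i\not\subset B(z,4\rho_{j_0})$.

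On $\mathcal A_k$, some loop is large or has a type in $[j_0,2k]$. Indeed, take $i$ and $j$ as in (5.1), and suppose that $L_i$ is neither large nor of type $j$. Let $j'<j$ be maximal such that $L_i\subset B(z,4\rho_{j'})$. Then $L_i$ leaves $B(z,2\rho_{j'})$, so it has type $j'$.

Consider a loop of type $j$. It is rooted in one of boundedly many balls $B(w,\rho_j')$, and it leaves the corresponding $B(w,3\rho_j')$. Apply Lemma 5.3 with $O=B(z,4\rho_j)$, and with $\gamma_J$ the part of $\Gamma_s(r)$ in $B(w,\rho_j')$. A walk from anywhere in $B(z,\rho_j)$ reaches $B(w,\rho_j')$ within $O$ with probability bounded below in terms of $\theta$. Together with Lemma 4.2, this gives
$$\mathbf P_\nu[\text{hit }\Gamma_s(r)\text{ before leaving }O]\le Ch_j(s)+o(1).$$
Hence the conditional probability that $\mathcal R_k$ holds and a loop of type $j$ exists is at most $C_2h_j(s)+o(1)$. Here $C_2$ depends only on $c_0$ and $d$.

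For large loops, apply Lemma 5.3 with $O=\mathbb R^d$, radius $\rho_{j_0}'$, a center $w$ with $|w-z|<\rho_{j_0}'/2$, and $J=\{i:\gamma_i\in B(z,\rho_k)\}$. The bound on $M_O$ does not depend on $k$. Since points are polar and $D$ is bounded, $\mathbf P_\nu[\text{hit }B(z,\rho_k)]$ is uniformly small when $k$, and then $n$, are large.

Thus, for such $k$ and $n$, and for every $s$ with $\gamma_s\in K$,
$$\mathbf P[\mathcal A_k\cap\mathcal R_k\mid\gamma]\le C_2\sum_{j=j_0}^{2k}h_j(s)+\frac14.$$
Consider the event that the sum is at most $1/(4C_2)$ for some such $s$. It is determined by $\gamma$, and on it the left side is at most $1/2$. So its probability is at most $2(1-\mathbf P[\mathcal A_k\cap\mathcal R_k])$. By Lemma 5.2, we may choose $k$ to make this less than $\eta$ for large $n$.

Off this event, for each $s$ some residue class of $j$ modulo 3 contributes at least $1/(12C_2)$ to the sum. Start a walk in $B(z,\rho_{2k})$, and use the scales of this class from the smallest to the largest. Barring accidents, on leaving $B(z,4\rho_j)$ the walk is still in $B(z,\rho_{j-3})$. So it misses $\Gamma_s(r)$ at all these scales with probability at most $e^{-1/(12C_2)}+o(1)$. This gives the statement with $\eta_0$, for $\epsilon=\rho_{2k}$.

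To finish, choose $m$ with $(1-\eta_0)^m<\eta/2$. Apply what we have proved $m$ times, each time with exceptional probability $\eta/m$. Use the radii $r_1:=r$ and $r_{l+1}:=\epsilon_l/2$, where $\epsilon_l$ is the value obtained for $r_l$. Barring accidents, a walk from $B(\gamma_s,\epsilon_m)$ has $m$ successive chances to hit $\Gamma_s(r)$, each with probability at least $\eta_0$. This proves (5.2). ∎

We can now adapt Schramm's argument against quasi-loops [Sch00, Section 3].

**Theorem 5.5.** *Every subsequential limit of $\gamma$ is a.s. a simple curve, which lies in $D$ apart from its last point.*

*Proof.* An **$(R,\epsilon)$-quasi-loop** is a pair $s<u$ with $|\gamma_s-\gamma_u|<\epsilon$ and $\operatorname{diam}\gamma[s,u]\ge R$. To prove simplicity, it suffices to show that for each $R$ the probability of a quasi-loop is small when $\epsilon$ is small and $n$ is large.

Fix $\zeta\in(0,R)$. Choose $K$ by (2.1) with $\zeta$ in place of $\eta$. Choose $r<R/20$, small enough for Proposition 5.4. Choose $M$ such that $\mathbf P[N_r(X)\ge M]<\zeta$ for large $n$. Let $\epsilon<r$ be given by Proposition 5.4 with $\eta:=\zeta/M^2$.

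Let $\sigma$ be one of the first $M$ times of the $r$-net of $X$. Let $A$ be an initial segment of $\mathsf{LE}(X[0,\sigma])$ that ends at one of the first $M$ times of its own $r$-net. Call $(\sigma,A)$ **unlucky** if, from time $\sigma$ on, $X$ visits a vertex $x$ with $\mathbf P_x[\text{hit }A]\ge1-\eta$ but never visits $A$. By the strong Markov property, each pair is unlucky with probability at most $\eta$. So an unlucky pair exists with probability at most $\zeta$.

Suppose that none of the exceptional events above occurs, and that there are no accidents. Let $s<u$ be a quasi-loop. Then $\gamma_s\in K$. Choose $m\in(s,u)$ with $|\gamma_m-\gamma_s|\ge10r$.

The path $X[a_m,a_u]$ has diameter at least $9r$, so it contains a net time $\sigma$. By (2.2), $\mathsf{LE}(X[0,\sigma])$ begins with $\gamma[0,m-1]$. The part of $\gamma[s,m-1]$ that follows $\Gamma_s(r)$ has diameter at least $7r$, so it contains a net time $q$ of this loop-erasure.

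Set $A:=\gamma[0,q]$, and note that $A\supset\Gamma_s(r)$. From time $\sigma$ on, $X$ avoids $A$ and visits $\gamma_u$. By (5.2), the pair $(\sigma,A)$ is unlucky, a contradiction. So a quasi-loop has probability at most $4\zeta+o(1)$.

Finally, take a joint limit of $(X,\gamma)$. The limit of $\gamma$ is contained in a Brownian curve with the same endpoints, and that curve meets $\partial D$ only at its last point. ∎

## 6. Splicing two chains

**Proposition 6.1.** *Let $V_n$ and $\tilde V_n$ be two sequences of chains satisfying* (B) *and* (I) *in $D$. Let their walks $X$ and $\tilde X$ start at vertices tending to $o\in D$. Then the Prohorov distance between the laws of $\mathsf{LE}(X)$ and $\mathsf{LE}(\tilde X)$ tends to $0$.*

We may take $o=0$. Fix a small $\delta>0$, write $\Sigma(t,b):=\{z:\operatorname{dist}(z_1/\delta-t,\mathbb Z)<b\}$, and set
$$U:=\Sigma(0,\tfrac18),\quad\Omega:=\Sigma(0,\tfrac13),\qquad\tilde U:=\Sigma(\tfrac12,\tfrac18),\quad\tilde\Omega:=\Sigma(\tfrac12,\tfrac13).$$
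Then $U$ is at distance $\delta/24$ from $\tilde\Omega$. Also, $\partial\tilde\Omega$ lies in $\Omega$, at distance $\delta/6$ from $\partial\Omega$. The same holds with the two families interchanged.

Let $D_\delta:=\{z\in D:\operatorname{dist}(z,\partial D)\ge\delta\}$. Let $S$ be the set of vertices of $V_n$ in $U\cap D_\delta$, and let $\tilde S$ be the set of vertices of $\tilde V_n$ in $\tilde U\cap D_\delta$.

By (2.1), choose $\delta'<\delta/100$ as follows. For large $n$, with probability at least $1-\delta$, the part of $X$ after it first leaves $D_{2\delta'}$ has diameter less than $\delta/4$. We require the same of $\tilde X$.

The **spliced chain** has vertex set $V_n\sqcup\tilde V_n$. At a vertex of $V_n$ it behaves as follows.

- In $\Omega$, it moves or dies as $X$ does.
- Outside $\Omega$ and outside $D_{\delta'}$, it dies.
- Outside $\Omega$ and in $D_{\delta'}$, it dies with probability $1/n$, and otherwise steps to a closest vertex of $\tilde V_n$.

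The rules on $\tilde V_n$ are symmetric, with $\tilde\Omega$ in place of $\Omega$. The probability $1/n$ serves only to make the lifetime finite, and we count such a death as an accident. Let $Z$ be the walk of this chain from $X_0$.

**Lemma 6.2.** *For large $n$, the walks $X$ and $Z$ can be coupled so that the following holds with probability at least $1-3\delta$. When suitably parameterized, they stay within distance $\delta$ of each other, and whenever one is at a vertex of $S$, the other is at the same vertex. The same is true of $\tilde X$, $Z$ and $\tilde S$.*

*Proof.* Let $\epsilon$ be much smaller than $\delta'$. The coupling proceeds in rounds of three stages. We describe it assuming that there are no accidents.

*Stage 1.* The walks start at the same vertex, and move together until they leave $\Omega$ or die. If they die, or leave $\Omega$ outside $D_{\delta'}$, the coupling ends. Otherwise $Z$ steps to a vertex of $\tilde V_n$ at distance $o(1)$.

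*Stage 2.* Run $X$ in $V_n$ and $Z$ in $\tilde V_n$, each until it leaves $\tilde\Omega$ or dies. By (B), both pieces approximate Brownian motion stopped on leaving $\tilde\Omega\cap D$. Couple them to be within $\epsilon$ of each other as curves, with probability $1-o(1)$. Neither piece visits $U$.

If $Z$ finishes outside $D_{\delta'}$, then its life is over, $X$ is outside $D_{2\delta'}$, and the coupling ends. Otherwise both walks are alive and close to $\partial\tilde\Omega$, and $Z$ steps back to $V_n$.

*Stage 3.* The walks are now in $V_n$, within $2\epsilon$ of each other. The ball of radius $\delta'/4$ about the position of $X$ lies in $\Omega\setminus U$ and in $D_{\delta'/4}$. Use Lemma 4.1 to make the walks leave this ball at the same vertex. Then begin a new round.

In each completed round $X$ travels at least $\delta/10$. Fix $M$ such that $\mathbf P[N_{\delta/10}(X)\ge M]<\delta$ for large $n$. Then fix $\epsilon$ so that Stage 3 fails with probability less than $\delta/(2M)$. The other failures and accidents in the first $M$ rounds have probability $o(1)$. After a failure, let the walks continue independently.

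When the coupling ends, $X$ is dead or outside $D_{2\delta'}$. Except with probability $\delta$, the rest of $X$ has diameter less than $\delta/4$, and so avoids $S$. This proves the first statement.

For $\tilde X$, interchange the two families and begin with Stage 2. This is possible because $\tilde X$ and $Z$ both start within $o(1)$ of $0\in\Omega$. ∎

*Proof of Proposition 6.1.* Let $\delta=\delta_n$ tend to $0$ so slowly that, for both sequences:

- the conclusion of Lemma 6.2 holds at $n$;
- a walk from $D_{\delta_n}$ makes a step longer than $\delta_n/100$ with probability at most $\delta_n$;
- for each rational ball with closure in $D$, the conclusion of Lemma 4.3 holds for $U$ and $\tilde U$ once $n$ is large.

Let $Y$ be the sequence of visits of $X$ to $S$. It is the walk of a chain on $S$, the **induced chain**. The visits to $S$ cut $X$ into pieces, which we call **gaps**.

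The largest diameter of a gap tends to $0$ in probability, for any starting vertices tending to a point of $D$. To see this, couple $X$ to converge a.s. to a Brownian curve. Gaps with diameter bounded below would have a subsequence tending to a nontrivial Brownian subarc. Such a subarc contains a piece inside $D$ on which the first coordinate is not constant. For large $n$, the corresponding piece of the gap lies in $D_{\delta_n}$ and crosses a whole slab of $U$. This is impossible without a step longer than $\delta_n/100$.

It follows that the induced chains satisfy (B). By the third requirement on $\delta_n$, they also satisfy (I). Since $Y_0\to o$ in probability, Theorem 5.5 shows that $\mathsf{LE}(Y)$ is tight with simple subsequential limits. Fix an ordering of $S$. By Lemma 3.1, the same is true of $E_SY$.

The path $E_SX$ is obtained from $E_SY$ by joining consecutive vertices by gaps of $X$, and adding the first and last gaps. So its distance from $E_SY$ tends to $0$, and its limits are simple too. By the observation in Section 2, deleting further loops does not change these limits. Order $V_n$ with $S$ first. Lemma 3.1 now shows that $\mathsf{LE}(X)$ and $\mathsf{LE}(Y)$ have asymptotically the same law.

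By Lemma 6.2, with probability tending to $1$, the sequence of visits of $Z$ to $S$ is also $Y$, and the gaps of $Z$ are also small. Order $V_n\sqcup\tilde V_n$ with $S$ first. The same argument shows that $\mathsf{LE}(Z)$ has asymptotically the law of $\mathsf{LE}(Y)$, and hence that of $\mathsf{LE}(X)$.

Now order $V_n\sqcup\tilde V_n$ with $\tilde S$ first. We find that $\mathsf{LE}(Z)$ also has asymptotically the law of $\mathsf{LE}(\tilde X)$. ∎

*Proof of Theorem 1.1 and Corollary 1.3.* Subsequences inherit (B) and (I). By tightness and Proposition 6.1, all subsequential limits, for all sequences of chains satisfying (B) and (I), have one and the same law. Section 8 shows directly that such a sequence exists for every $D$. This defines $\Lambda_{D,o}$, and Theorem 5.5 shows that the curve is simple.

Let $d=2$, and let $\phi:D\to D'$ be conformal. Take a sequence satisfying (B) and (I) in $D$, and kill it on leaving $D_{\delta_n}$. Give each remaining vertex a second position, by applying $\phi$. The map $\phi$ is uniformly continuous on compact sets, and takes Brownian curves in $D$ to Brownian curves in $D'$. So if $\delta_n\to0$ slowly enough, the two sets of positions satisfy (B) in $D$ and in $D'$, respectively. Both satisfy (I).

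In a joint limit of the two embeddings of the loop-erased path, $\phi$ maps each initial segment of the first curve that lies in $D$ to an initial segment of the second curve. Both curves reach the boundary only at their ends. Hence $\phi_*\Lambda_{D,o}=\Lambda_{D',\phi(o)}$.

By [LSW04, Theorem 1.3], the reversed LERW on the square grid in the unit disk converges, as a curve, to radial SLE$_2$. This identifies $\Lambda$ in the disk, and conformal invariance identifies it in every simply connected $D$.

Now let $d=3$, and take a sequence satisfying (B) and (I) whose vertices lie in $D$. Set $h_n(v):=\mathbf E_v\,h(X_T)$. The matrix $p(v,w)h_n(w)/h_n(v)$ defines a chain whose walk has density $h(X_T)/h_n(X_0)$ with respect to $X$. This density is bounded below, so (I) persists. By the Kelvin transform, $h$ is harmonic and $\phi$ takes the $h$-transform of Brownian motion to a time change of Brownian motion. So the new chains, with positions moved by $\phi$, satisfy (B) in $\phi(D)$. Since loop-erasure preserves $X_T$, the corollary follows. ∎

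## 7. The spanning tree

**Lemma 7.1.** *Assume* (B) *and* (I)*, and let $\gamma^n$ be the LERW from $x_n\to o\in D$. Every subsequence has a further subsequence that can be coupled so that the following holds a.s. The curves $\gamma^n$ tend to a curve $\gamma$, and the chains killed on hitting $\gamma^n$ satisfy* (B) *and* (I) *in $D\setminus\gamma$.*

*Proof.* Consider the countably many triples $(K,r,\eta)$ allowed in Proposition 5.4 for which $K=D_{1/l}$ and $r,\eta$ are rational. Let $\epsilon_n(K,r,\eta)$ be the supremum of those $\epsilon\le1$ for which (5.2) holds for all the relevant $s$ and $x$. By the proposition, no limit law of $\epsilon_n(K,r,\eta)$ has an atom at $0$.

Pass to a subsequence and use Skorokhod's representation. We may then assume that a.s. $\gamma^n\to\gamma$, the longest step of $\gamma^n$ tends to $0$, and all the $\epsilon_n(K,r,\eta)$ have positive limits. Condition (I) in $D\setminus\gamma$ is immediate.

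To check (B), start a walk at $v_n\to v\in D\setminus\gamma$, and fix a rational $\eta>0$. Take $K_0$ from (2.1) for this walk. Take a triple $(K,r,\eta)$ with $K_0$ in the interior of $K$ and with $r<\eta$. Let $\epsilon$ be small, and stop the walk when it first comes within $\epsilon$ of a vertex of $\gamma^n$.

If the walk is then in $K_0$, it hits $\gamma^n$ within distance $2r$, with probability at least $1-\eta$. If it has left $K_0$, then (2.1) applies. So, except with probability $2\eta$, the killed walk is within $2\eta$ of the stopped walk. As $n\to\infty$ and then $\epsilon\to0$, the stopped walk tends to Brownian motion stopped on $\gamma\cup\partial D$. ∎

*Proof of Theorem 1.2.* Assume (I), and suppose first that the $o_l$ are distinct. The first branch converges, by Theorem 1.1. Its limit is contained in a Brownian curve, so it a.s. avoids $o_2,\dots,o_m$. Given the first branch, the rest of Wilson's algorithm is Wilson's algorithm for the chain killed on that branch. Lemma 7.1 and induction on $m$, over all bounded open sets, give (ii).

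If $x_n$ and $y_n$ tend to the same point, generate the branch of $x_n$ first and apply (5.2) with $s=0$. For every small $r$, with probability tending to $1$, the two branches differ only inside $B(x_n,r)$. So repeated points have no effect.

Conversely, assume (ii), and let $x_n,y_n\to z$. Each of the two branches is contained in their union, and has the same limit law as the union. Nested random compact sets with the same law are a.s. equal. Hence the Hausdorff distance between the two branches tends to $0$ in probability.

Generate the branches by independent walks $X$ from $x_n$ and $W$ from $y_n$, in this order. Fix a ball $B(z,r)$ with closure in $D$, and fix $\eta>0$. Since points are polar, there are radii $r>r_1>2r_2>0$ such that for large $n$, with probability at least $1-\eta$:

- neither walk returns to $B(z,r_1)$ after leaving $B(z,r)$;
- $X$ does not return to $B(z,2r_2)$ after leaving $B(z,r_1)$.

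Suppose that this happens, and that the walks do not meet in $B(z,r)$. Then $W$ visits no vertex of $\mathsf{LE}(X)$ in $B(z,r_1)$. So the branch of $y_n$ consists of vertices of $W$, and possibly of a terminal segment of $\mathsf{LE}(X)$ that avoids $B(z,2r_2)$.

Let $v$ be the first vertex of $\mathsf{LE}(X)$ outside $B(z,r_2)$. Barring accidents, $v\in B(z,3r_2/2)$. Since the branches are close, $W$ must pass within $o(1)$ of $v$, apart from an event of probability $o(1)$. But $W$ is independent of $v$, and $|v-z|\ge r_2$. By (B), such a passage has probability $o(1)$.

The walks therefore meet in $B(z,r)$ with probability at least $1-\eta-o(1)$. This proves (I), even with $c_0=1$. ∎

## 8. Checking the hypotheses

**Planar graphs.**
Suppose that the chains move along the edges of graphs embedded in the plane with straight edges, and that (B) holds. Let $x_n,y_n\to z$. With probability tending to $1$, before leaving $B(z,r)$ the walk from $x_n$ traces a closed path that surrounds $y_n$. The walk from $y_n$ must cross this path, and can do so only at a vertex. So (I) holds. (The theorem of [YY11] assumes convergence from one starting point only, and is therefore not a special case of ours.)

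**A second moment bound.**
The following calculation is standard; compare [LR91]. Consider two independent walks, in discrete or continuous time, from vertices $x,y$ of a set $A$. Let $G(u,v)$ be the expected time spent at $v$ during $[0,N]$ by a walk from $u$. Set $M^2:=\sup_{u\in A}\sum_{v\in A}G(u,v)^2$. Then

$$\mathbf P[\text{the walks visit a common vertex of }A\text{ by time }N]\ge\frac{\bigl(\sum_{v\in A}G(x,v)G(y,v)\bigr)^2}{4M^4}. \tag{8.1}$$

Indeed, let $l$ and $l'$ be the occupation times of the two walks, and put $J:=\sum_{v\in A}l(v)l'(v)$. The numerator is $(\mathbf EJ)^2$. By the Markov property,
$$\mathbf E[l(u)l(v)]\le G(x,u)G(u,v)+G(x,v)G(v,u).$$
The right side has norm at most $2M^2$ in $\ell^2(A\times A)$, and the same holds for $l'$. By Cauchy–Schwarz, $\mathbf E[J^2]\le4M^4$. This gives (8.1).

*Proof of Corollary 1.4(a).* The rescaled walk converges to Brownian motion [Sko57]. Since $D$ is tame, this gives (B).

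To check (I), make the walk lazy. This changes neither its range nor its loop-erasure. The sequence $\beta_k$ is regularly varying with index $1/2$. By the local limit theorem [Rva62], for large $k$ the $k$-step probabilities satisfy
$$p_k(v)\le C\beta_k^{-d}\ \text{ for all }v,\qquad p_k(v)\ge c\beta_k^{-d}\ \text{ for }|v|\le4\beta_k.$$

Fix $t>0$, and choose $N=N(\delta)$ such that $\delta\beta_N\to t$. Apply (8.1) to the unkilled walk, with $A=\mathbb Z^d$. Since $d/4<1$, Karamata's theorem gives
$$M\le\sum_{k\le N}\|p_k\|_2\le CN\beta_N^{-d/2}.$$
Since $|x-y|=o(\beta_N)$, the terms with $k\in[N/2,N]$ give
$$\sum_vG(x,v)G(y,v)\ge cN^2\beta_N^{-d}.$$
So for small $\delta$, the right side of (8.1) is at least a constant $c'>0$ that does not depend on $t$. Given $r$, choose $t$ so small that each rescaled walk leaves $B(z,r)$ by time $N$ with probability less than $c'/4$. Then (I) holds with $c_0=c'/2$. ∎

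This also supplies chains satisfying (B) and (I) in an arbitrary bounded open $D$. Exhaust $D$ by interiors of finite unions of closed dyadic cubes; these sets are tame. Kill simple random walk on $n^{-1}\mathbb Z^d$ when it leaves the $k(n)$-th set, where $k(n)\to\infty$ slowly.

For random media the following observation is convenient.

**Lemma 8.1 (One starting point suffices).** *Let $D$ be connected, and let every point of $D$ be a limit of vertices. Suppose that the longest possible step tends to $0$, and that death is possible only within distance $o(1)$ of $\partial D$. If* (I) *holds, and the convergence in* (B) *holds for one sequence $x_n\to o\in D$, then* (B) *holds.*

*Proof.* The proof of Lemma 4.1 used (B) only to exclude accidents, so that lemma applies. Let $y_n\to z\in D$ and $\eta>0$. For small $\epsilon$ and large $n$, the walk from any vertex of $B(z,\epsilon)$ is then within Prohorov distance $\eta$ of the walk from $y_n$.

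The walk from $x_n$ enters $B(z,\epsilon)$ with probability bounded below. Given this event, its remainder converges in law to Brownian motion from a random point of $\overline{B(z,\epsilon)}$. By the Markov property, this remainder is a mixture of walks from $B(z,\epsilon)$. Now let $\epsilon$ and $\eta$ tend to $0$. ∎

*Proof of Corollary 1.4(b).* Let $Y$ be the walk on the cluster with rate-one holding times. We use two known results.

First, for almost every configuration, the rescaled walk from a fixed vertex converges to a nondegenerate isotropic Brownian motion [BB07], [MP07].

Second, by [Bar04, Theorem 1], there are random times $t_u$, with stretched exponential tails, such that for $s\ge t_u\vee|u-v|_1$,
$$c\,s^{-d/2}e^{-C|u-v|^2/s}\le\mathbf P_u[Y_s=v]\le C\,s^{-d/2}e^{-c|u-v|^2/s}. \tag{8.2}$$

Set $R:=1/\delta$. By Borel–Cantelli, a.s. $t_u\le R^{1/4}$ for all cluster vertices with $|u|\le R^2$, once $R$ is large. Fix $B(z,r)$ and a small $t>0$. Let $N:=t^2R^2$, and let $A$ be the part of the cluster in $B(Rz,Rr)$.

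By reversibility and (8.2), for $u\in A$ and $s\ge R^{1/4}$,
$$\|\mathbf P_u[Y_s=\cdot\,]\|_2^2\le C\,\mathbf P_u[Y_{2s}=u]\le Cs^{-d/2}.$$
So $M\le R^{1/4}+CN^{1-d/4}\le C'N^{1-d/4}$ for large $R$. By the ergodic theorem, the cluster has at least $cN^{d/2}$ vertices in $B(Rz,\sqrt N)$. For each such vertex $v$, (8.2) gives $G(x,v),G(y,v)\ge cN^{1-d/2}$. Thus the right side of (8.1) is at least a constant that does not depend on $t$.

It remains to see that for small $t$ the walks are unlikely to leave $A$ by time $N$. By the strong Markov property, it suffices that $\mathbf P_u[|Y_s-u|>rR/4]$ be small, uniformly in $s\le N$ and $u\in B(Rz,2Rr)$. For the terms with $|u-v|_1\le s$, this follows from (8.2). For the other terms, it follows from the Carne–Varopoulos bound $\mathbf P_u[Y_s=v]\le Ce^{-c|u-v|_1}$, valid when $|u-v|_1>s$ (see [Bar04, Section 1]). This proves (I).

Lemma 8.1 now gives (B) in a large ball about $0$ that contains $\overline D$. Since $D$ is tame, (B) in $D$ follows. ∎

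## 9. Remarks about what is left open

Condition (I) is necessary for the convergence of the tree, but not for the convergence of a single path. Two disjoint copies of the square grid show this. We do not know a necessary and sufficient condition for a single path.

Our hypotheses concern only macroscopic scales, and so do our conclusions. For simple random walk, the LERW is known to converge in its natural parameterization ([LV21], [LS18]). We have not proved this for the examples of Corollary 1.4. Nor have we proved convergence of the whole tree in the topology of [Sch00]. Both seem likely for those examples, but would require estimates at intermediate scales.
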